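\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amsfonts,amscd,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex
plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\id}{\operatorname{\sf id}}
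\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\title{Nil-groups and Hochschild dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

Some parts of algebraic $K$-theory are much closer to homological
algebra than the whole. One of them is the relative $K$-theory of a
nilpotent ideal. Over $\QQ$, Goodwillie \cite{good} identified it
with cyclic homology. Over a finite field, it is again represented by
a chain complex, and Kaledin \cite{ka} has given a construction of
this complex by functor homology, in order to make it accessible to
homological methods. Another such part consists of the
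Nil-groups. The simplest of these are the groups
$NK_i(A)=K_i(A[t])/K_i(A)$ of Bass. Their twisted versions, due to
Farrell and Waldhausen, obstruct Mayer--Vietoris sequences for skew
Laurent extensions and amalgamated products. Nil-groups are also
relative $K$-groups of a square-zero ideal, except that the ideal
sits in homological degree $-1$.

For each of the two parts there is a fundamental theorem, and each
theorem has a hypothesis that often fails. By Quillen \cite{qui} and
Waldhausen \cite{wald}, Nil-groups vanish in non-negative degrees if
$A$ is regular and {\em coherent}. Regularity is common: the group
ring $\Z[G]$ has finite global dimension as soon as $G$ has a
finite-dimensional classifying space. Coherence fails already when
$G$ is a product of two non-abelian free groups. On the other side,
the theorems of Goodwillie and Dundas--Goodwillie--McCarthy
\cite{DGM} require the rings to be {\em connective}. The smooth and
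proper DG algebras of non-commutative geometry usually are not.

\medskip

In this paper we show that both hypotheses can be replaced by one
homological condition: the diagonal bimodule should have finite
projective dimension. Our main result is Theorem~\ref{nil}, a
d\'evissage theorem with no coherence assumption. It implies that
{\em Nil-groups of an algebra of finite Hochschild dimension vanish
in all degrees}. For group rings, this gives the following, with $\Z$
replaced by any regular Noetherian ring if one wishes.
\begin{enumerate}
\item For every group $G$ of finite cohomological dimension, the
  groups $NK_i(\Z[G])$ and their twisted versions vanish for all $i
  \in \Z$.
\item There is a Mayer--Vietoris sequence for the $K$-theory of any
  graph of groups whose edge groups have finite cohomological
  dimension.
\item Among groups of finite cohomological dimension, the property
  that the assembly map $BG_+ \wedge \K(\Z) \to \K(\Z[G])$ is an
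  equivalence is preserved by amalgamated products, HNN extensions
  and semidirect products with $\Z$. In particular, the Whitehead
  group, the reduced class group and the negative $K$-groups vanish
  for every poly-free group, and for every group with a finite
  hierarchy.
\end{enumerate}
The theorem also shows that the $K$-theory of a smooth and proper DG
algebra is homotopy invariant. The same method, with all shifts
reversed, gives Theorem~\ref{trunc}: the theorems of Goodwillie and
Dundas--Goodwillie--McCarthy hold for nilpotent deformations of
smooth and proper DG algebras. In particular, over $\QQ$ and $\F_p$,
the relative $K$-theory of such a deformation is an Eilenberg-Maclane
spectrum, as it is for the rings considered in \cite{ka}.

Statements (i)--(iii) are predicted by the Farrell--Jones conjecture
\cite{FJ,LR}. As far as we know, they have so far been obtained only
from some coherence hypothesis, as in \cite{wald}, or from the
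conjecture itself. The latter is known for hyperbolic groups
\cite{BLR} and for many other classes, among them poly-free groups
whose defining series is normal \cite{BKW}. Bartels and L\"uck
\cite{BL} have proved the analogs of (ii) and (iii) for homotopy
$K$-theory, where Nil-groups are absent by design. We do not prove
the Farrell--Jones conjecture for a general group of finite
cohomological dimension. For regular coefficients, we reduce it to
its version for homotopy $K$-theory. The Dundas--Goodwillie--McCarthy
theorem has been extended to categories with a bounded weight
structure in \cite{ES}, and to categories with a finite resolution by
connective rings in \cite{LS}; we assume no such structure.

We use two deep results, both recalled below: a theorem of Land and
Tamme \cite{LT2} on pushouts of rings, and a theorem of Burklund and
Levy \cite{BuL} on coconnective rings. The device of trading an ideal
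for a more highly connected one comes from \cite{LT1}. Presenting a
DG category as a quotient of a triangular one, and treating
d\'evissage as dual to nilpotent invariance, are ideas found in the
work of Efimov \cite{ef1,ef2}. The new step is
Proposition~\ref{retr}. It was suggested by the cyclic invariance of
traces, in the forms studied in \cite{trace} and \cite{DKR}.

\medskip

Section~\ref{heu.sec} explains the argument informally, and nothing
else depends on it. Section~\ref{pre.sec} fixes notation and recalls
the results that we use. Precise statements are in
Section~\ref{sta.sec}, and the proofs are in Section~\ref{proof.sec}.

\section{Heuristics.}\label{heu.sec}

Let $A$ be an algebra over a field $k$. The groups $NK_i(A)$ measure
nilpotent endomorphisms of finitely generated projective
$A$-modules. The classical way to kill such an endomorphism is to
filter the module by the kernels of its powers. Without coherence,
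these kernels need not be finitely generated, and they have no class
in $K$-theory.

There is, however, a supply of DG algebras for which d\'evissage
works with no finiteness conditions. These are the DG algebras $B$
with $H_0(B)=k^l$ and $H_i(B)=0$ for $i>0$. The negative homology of
$B$ can be as large as one likes. Perfect $B$-modules still carry a
bounded $t$-structure whose heart is a category of finite length, and
$\K(B) \cong \K(k)^l$.

Now consider the algebra $B$ of triangular $l \times l$ matrices with
entries in $k$ on the diagonal and in $A$ above it. A resolution of
length $l-1$ by free $A$-modules can be read as a complex of
$B$-modules, since its differential is strictly triangular. If the
diagonal bimodule of $A$ has such a resolution, then every $A$-module
has one, functorially, and the derived category of $A$ becomes a
retract of the derived category of $B$. The retraction does not
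preserve perfect complexes, so it tells us nothing about $\K(A)$. But
its failure to do so does not change when we thicken $A$ by an ideal
$I$, and $B$ by the ideal of {\em all} $l \times l$ matrices over
$I$. The failure therefore cancels in relative $K$-theory, and the
relative $K$-theory of $A$ is a retract of that of $B$.

What we gain is that $B$, unlike $A$, can be regraded. Conjugating by
a diagonal matrix of shifts, we can move all its off-diagonal entries
to negative degrees, or all of them to positive degrees. The entries
of the ideal then move in both directions, but by a bounded
amount. So if $I$ lies in very negative degrees, d\'evissage applies,
and if it lies in very positive degrees, the theorems on connective
rings apply.

It remains to pass from such remote ideals to the ones we care
about. This is done by induction on the degree. The Land--Tamme
theorem expresses the effect of adjoining cells of degree $-n$
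through an ideal in degrees $\leq -n-1$, and there is a similar step
in the positive direction.

\section{Preliminaries.}\label{pre.sec}

\subsection{Rings and modules.}

We work with stable $\infty$-categories as in \cite{HA}. A {\em ring}
is an associative ring spectrum, and an {\em ordinary ring} is one
concentrated in degree $0$. The reader who only wants the
applications may take all rings to be DG rings. Degrees are
homological, and $M[1]$ is the suspension of $M$. An object is {\em
$n$-connective} if it has no homotopy in degrees $<n$. Tensor
products, limits and colimits are derived, and $\Hom$ is the mapping
spectrum.

For a ring $A$, we write $\D(A)$ for the category of right
$A$-modules, and $\Perf(A) \subset \D(A)$ for its subcategory of
compact objects. The cone of a ring map $A \to S$ is an $A$-bimodule
denoted $S/A$. The tensor algebra of an $A$-bimodule $M$ is denoted
$T_A(M)$; it has an augmentation $T_A(M) \to A$ with fiber $M
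\otimes_A T_A(M)$.

Assume given a small stable category $\C$, a thick subcategory $\Pp
\subset \C$, and an object $y \in \C$. Let $c_\alpha \to y$ be a
filtered system with $c_\alpha \in \Pp$ such that $\colim
\Hom(c,c_\alpha) \cong \Hom(c,y)$ for all $c \in \Pp$. Then the
standard formula for maps in a Verdier quotient \cite[Theorem
I.3.3]{NS} reads
\begin{equation}\label{quot}
\Hom_{\C/\Pp}(z,y) \cong
\Cone\bigl(\colim_\alpha\Hom(z,c_\alpha) \to \Hom(z,y)\bigr),
\qquad z \in \C.
\end{equation}

\subsection{Localizing invariants.}\label{loc.subs}

A {\em localizing invariant} $E$ is a functor from small stable
categories to spectra that inverts idempotent completions and sends
Verdier sequences $\Pp \to \C \to \C/\Pp$ to fiber sequences. We put
$E(A)=E(\Perf(A))$. For a ring map $S \to A$, we denote by $E(S,A)$
the fiber of $E(S) \to E(A)$. The main example is non-connective
$K$-theory $\K$. It commutes with filtered colimits of rings.

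Let $k$ be an ordinary commutative ring. Following \cite{LT1}, say
that $E$ is {\em truncating over $k$} if $E(R) \to E(\pi_0R)$ is an
equivalence for every connective DG $k$-algebra $R$. We need the
following examples, all discussed in \cite{LT1}.
\begin{enumerate}
\item The fiber of the cyclotomic trace $\K \to TC$ is truncating
  over any $k$, by \cite{DGM}.
\item If $k$ contains $\QQ$, then the fiber of the Chern character
  $\K \to HC^-(-/\QQ)$ and periodic cyclic homology $HP(-/\QQ)$ are
  truncating over $k$, by \cite{good0,good}.
\item If $k$ contains $\F_p$, then $\K[1/p]$ is truncating over $k$.
\end{enumerate}

\subsection{Pushouts.}

Assume given ring maps $A_1 \leftarrow A_0 \to A_2$. We denote their
pushout in rings by $A_1 *_{A_0} A_2$. Restriction of scalars gives
an equivalence
\begin{equation}\label{push.mod}
\D(A_1 *_{A_0} A_2) \cong \D(A_1) \times_{\D(A_0)} \D(A_2).
\end{equation}

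\begin{theorem}[Land--Tamme \cite{LT2}]\label{LT}
The fibered product
$$
C = A_1 \times_{A_1 \otimes_{A_0} A_2} A_2
$$
has a natural ring structure such that $A_0 \to C$ and the two
projections are ring maps. For every localizing invariant $E$, there
is a cartesian square
$$
\begin{CD}
E(C) @>>> E(A_2)\\
@VVV @VVV\\
E(A_1) @>>> E(A_1 *_{A_0} A_2),
\end{CD}
$$
compatible with the obvious square that has $E(A_0)$ in the corner.
\end{theorem}

Let us recall where the square comes from. Consider the category of
triples $\langle Y_1,Y_2,f \rangle$, with $Y_i \in \D(A_i)$ and an
$A_0$-linear map $f:Y_1 \to Y_2$. Its subcategory $\C$ of compact
objects has a semiorthogonal decomposition into $\Perf(A_1)$ and
$\Perf(A_2)$. The functor that sends a triple to the fiber of $f$ is
corepresented by a compact object with endomorphism ring $C$, and the
right orthogonal to this object is \eqref{push.mod}. So, up to
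idempotent completion, there is a Verdier sequence
\begin{equation}\label{verd}
\Perf(C) \longrightarrow \C \longrightarrow \Perf(A_1 *_{A_0} A_2).
\end{equation}
For a diagram of DG algebras over a commutative ring $k$, the
sequence \eqref{verd} is $k$-linear. Theorem~\ref{LT} then also
applies to $E(A \otimes_k -)$ for any DG $k$-algebra $A$.

Let $I_1$, $I_2$ be the fibers of the maps $A_0 \to A_1$, $A_0 \to
A_2$. The definition of $C$ gives fiber sequences of $A_0$-bimodules
\begin{equation}\label{C.fib}
I_1 \otimes_{A_0} A_2 \to C \to A_1, \qquad
I_1 \otimes_{A_0} I_2 \to A_0 \to C.
\end{equation}

We will often use pushouts of a special form. Given a ring map $A \to
S$ and a map of $A$-bimodules $W \to S$, put
$$
S\langle W \rangle = A *_{T_A(W)} S,
$$
where $T_A(W) \to A$ is the augmentation. This is the universal ring
under $S$ equipped with a nullhomotopy of the bimodule map from
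$W$. As an $A$-bimodule, it has the usual exhaustive increasing
filtration by the number of new letters (see \cite[proof of Lemma
6.2]{SS}), with graded pieces
\begin{equation}\label{cells}
S \otimes_A (W[1] \otimes_A S)^{\otimes_A j}, \qquad j \geq 0.
\end{equation}
The nullhomotopy gives a filtered map $\Cone(W \to S) \to S\langle W
\rangle$. On graded pieces, it is the identity for $j=0$, and the
unit map $W[1] \to S \otimes_A W[1] \otimes_A S$ for $j=1$.

\subsection{Negative bimodules.}

A right $A$-module $M$ has {\em Tor-amplitude $\leq a$} if $M
\otimes_A Y$ lies in degrees $\leq a$ for every left $A$-module $Y$
that lies in degrees $\leq 0$.

\begin{defn}
An $A$-bimodule is {\em $n$-negative} if it has Tor-amplitude $\leq
-n$ as a right $A$-module.
\end{defn}

The diagonal bimodule $A$ is $0$-negative. If $A$ is ordinary, then
so is any bimodule that is flat as a right module. The class of
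$n$-negative bimodules is closed under extensions and filtered
colimits. If $M$ is $n$-negative and $M'$ is $n'$-negative, then $M
\otimes_A M'$ is $(n+n')$-negative and $M[-1]$ is $(n+1)$-negative.

\subsection{Regular rings.}

We call an ordinary ring {\em regular} if it is left and right
Noetherian, and all its finitely generated left and right modules
have finite projective dimension. It need not be commutative.

\begin{theorem}[Burklund--Levy]\label{BuL}
Let $B$ be a ring with $\pi_iB=0$ for $i>0$. Assume that $\pi_0B$ is
regular, and that $B/\pi_0B$ has Tor-amplitude $\leq -1$ as a right
$\pi_0B$-module. Then $\K(\pi_0B) \to \K(B)$ is an equivalence.
\end{theorem}

In degrees $\geq 0$, this is a special case of \cite[Theorem
1.1]{BuL}. The hypotheses pass to the Laurent polynomial rings
$B[t_1^{\pm1},\dots,t_j^{\pm1}]$, and $K_{-j}(B)$ is a natural direct
summand of $K_0$ of this ring. This gives the negative degrees.

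\section{Statements.}\label{sta.sec}

\subsection{Rings of finite dimension.}

Assume given a ring map $k \to A$. Call an $A$-bimodule {\em induced}
if it has the form $Q \otimes_k A$ for some $A$-$k$-bimodule $Q$. No
finiteness condition is imposed on $Q$.

\begin{defn}\label{fd}
The ring $A$ has {\em finite dimension over $k$} if the diagonal
bimodule lies in the thick subcategory generated by the induced
bimodules. A DG algebra $A$ over an ordinary commutative ring $k$ has
{\em finite Hochschild dimension} if the diagonal bimodule lies in
the thick subcategory of $\D(A^o \otimes_k A)$ generated by all
direct sums of copies of $A \otimes_k A$.
\end{defn}

The second condition implies the first. For an ordinary flat
$k$-algebra, it says that $A$ has finite projective dimension as a
bimodule.

\begin{exa}\label{sm.exa}
A DG $k$-algebra is {\em smooth} if the diagonal bimodule is perfect,
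and {\em proper} if it is perfect over $k$. A smooth DG algebra has
finite Hochschild dimension. A proper one is bounded below and has
bounded Tor-amplitude over $k$.
\end{exa}

\begin{exa}\label{gr.exa}
Let $k$ be an ordinary ring, and let $G$ be a group of finite
cohomological dimension, so that $\Z$ has a resolution $P_\bullet$ of
finite length by projective $\Z[G]$-modules. Then $P_\bullet
\otimes_\Z k[G]$, with the diagonal action of $G$ on the left, is a
resolution of the bimodule $k[G]$. Its terms are summands of direct
sums of copies of $\Z[G] \otimes_\Z k[G] \cong k[G] \otimes_k
k[G]$. Thus $k[G]$ has finite dimension over $k$.
\end{exa}

\subsection{The two theorems.}

We begin with the d\'evissage theorem.

\begin{theorem}\label{nil}
Let $k$ be a regular ring, and let $A$ be a ring of finite dimension
over $k$ that has Tor-amplitude $\leq a$ as a right $k$-module, for
some integer $a \geq 0$. Then for every ring map $A \to S$ such that
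$S/A$ is $1$-negative, the map $\K(A) \to \K(S)$ is an equivalence.
\end{theorem}

\begin{corr}\label{nil.corr}
Let $A$ be as in Theorem~\ref{nil}.
\begin{enumerate}
\item We have $\K(A) \cong \K(T_A(M))$ for every $0$-negative
  bimodule $M$.
\item We have $\K(A) \cong \K(A[t_1,\dots,t_r])$ for all $r$, so that
  $\K(A)$ coincides with the homotopy $K$-theory $KH(A)$.
\item If $A \to A_1$ and $A \to A_2$ are ring maps such that $A_1/A$
  and $A_2/A$ are $0$-negative, then there is a fiber sequence
$$
\K(A) \longrightarrow \K(A_1) \oplus \K(A_2) \longrightarrow
\K(A_1 *_A A_2).
$$
\end{enumerate}
\end{corr}

By Example~\ref{sm.exa}, this applies to every smooth and proper DG
algebra over a commutative regular ring. For ordinary rings, (i)
includes the skew polynomial ring $A_\alpha[t]$ for any automorphism
$\alpha$, and the hypothesis in (iii) holds if the two maps are
injective and their cokernels are flat right $A$-modules.

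The second theorem needs no regularity.

\begin{theorem}\label{trunc}
Let $k$ be an ordinary commutative ring, and let $A$ be a DG
$k$-algebra that is bounded below and has finite Hochschild
dimension. Let $R \to R'$ be a map of connective DG $k$-algebras such
that $\pi_0R \to \pi_0R'$ is surjective with nilpotent kernel. Then
for every localizing invariant $E$ truncating over $k$, the map
$E(A \otimes_k R) \to E(A \otimes_k R')$ is an equivalence.
\end{theorem}

\begin{corr}\label{trunc.corr}
In the assumptions of Theorem~\ref{trunc}, write $A_R = A \otimes_k
R$ and $A_{R'} = A \otimes_k R'$. Then the cyclotomic trace is an
equivalence
$$
\K(A_R,A_{R'}) \cong TC(A_R,A_{R'}).
$$
If $k$ contains $\QQ$, then $K_i(A_R,A_{R'}) \cong
HC_{i-1}(A_R,A_{R'})$ for all $i \in \Z$, with cyclic homology taken
over $\QQ$. If $k$ contains $\F_p$, then $\K(A_R,A_{R'})$ is an
Eilenberg-Maclane spectrum with $p$-primary torsion homotopy groups.
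\end{corr}

Taking $R=k$ and $R'=k/I$ for a nilpotent ideal $I$, we see that this
covers all smooth and proper deformations, not only the constant
ones.

\begin{remark}
Neither hypothesis on $A$ in Theorem~\ref{nil} can be dropped. The
ring $\QQ[\varepsilon]/\varepsilon^2$ has infinite dimension over
$\QQ$, and its group $NK_1$ is non-zero. The DG algebra $\QQ[u]$ with
$u$ of degree $2$ is smooth but not bounded above, and its group
$NK_3$ is non-zero by \cite{good}.
\end{remark}

\subsection{Group rings.}

Fix a regular ring $k$. For a group $G$, denote by $\Wh^k(G)$ the
cone of the assembly map $BG_+ \wedge \K(k) \to \K(k[G])$. The
Farrell--Jones conjecture predicts that $\Wh^k(G)=0$ if $G$ is
torsion-free. For $k=\Z$, the homotopy groups of this spectrum in
degrees $1$, $0$ and $i<0$ are the Whitehead group $\Wh(G)$, the
reduced class group $\wt{K}_0(\Z[G])$, and $K_i(\Z[G])$. All actions
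on trees are assumed to be without inversions.

\begin{corr}\label{gr.corr}
\begin{enumerate}
\item If $G$ has finite cohomological dimension, then
  Corollary~\ref{nil.corr} applies to $A=k[G]$. In particular, for
  every automorphism $\alpha$ of $k[G]$, we have
$$
\K(k[G]_\alpha[t]) \cong \K(k[G]) \cong KH(k[G]).
$$
\item Let $G$ act on a tree, and assume that all edge stabilizers
  $G_e$ have finite cohomological dimension. Then there is a fiber
  sequence
$$
\bigoplus_e \K(k[G_e]) \longrightarrow \bigoplus_v \K(k[G_v])
\longrightarrow \K(k[G]),
$$
  where the sums run over the orbits of edges and vertices. The same
  holds with $\Wh^k(-)$ in place of $\K(k[-])$.
\end{enumerate}
\end{corr}

For example, if $H$ has finite cohomological dimension and
$\Wh^k(H)=0$, then $\Wh^k(H \rtimes \Z)=0$ for every action of $\Z$
on $H$.

Say that a group has a {\em hierarchy of length $0$} if it is
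trivial, and a {\em hierarchy of length $n+1$} if it acts on a tree
so that all vertex stabilizers have hierarchies of length $n$. A
poly-free group, that is, a group with a finite subnormal series
whose quotients are free, has a hierarchy. So does the fundamental
group of a manifold of any dimension that can be reduced to simply
connected pieces by finitely many successive cuts along two-sided
$\pi_1$-injective hypersurfaces.

\begin{corr}\label{hier}
If $G$ has a hierarchy of finite length, then $\Wh^k(G)=0$. In
particular, $\Wh(G)$, $\wt{K}_0(\Z[G])$ and $K_i(\Z[G])$, $i<0$, all
vanish.
\end{corr}

\section{Proofs.}\label{proof.sec}

\subsection{Triangular models.}

The first step is to factor the identity functor of $\D(A)$ through
modules over a triangular ring.

\begin{lemma}\label{model}
Let $A$ have finite dimension over $k$. Then there is an integer $l
\geq 1$ with the following property. For every $m \in \Z$, there
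exist a ring $B$, a ring map $k^l \to B$, and colimit-preserving
functors
$$
F:\D(A) \to \D(B), \qquad G:\D(B) \to \D(A)
$$
such that
\begin{enumerate}
\item $G \circ F \cong \id$,
\item $G(B) \cong \bigoplus_{i=1}^l A[im]$, where the $i$-th factor
  of $k^l$ acts on the $i$-th summand by left multiplication, and
\item $B/k^l \cong \bigoplus_{1 \leq j < i \leq l}A[(j-i)m]$ as a
  right $k^l$-module, where the $i$-th factor acts on the summands
  with index $i$ by right multiplication.
\end{enumerate}
If $A$ is a DG $k$-algebra of finite Hochschild dimension, then $B$
can be chosen to be a DG $k$-algebra, and $F$, $G$ to be $k$-linear.
\end{lemma}

\begin{proof}
By definition, $A$ is a retract of a bimodule $\Phi$ that has a
finite filtration with induced graded pieces. A countable sum of
copies of $\Phi$ has such a filtration too. The telescope of the
idempotent presents $A$ as the cone of an endomorphism of this
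sum. Therefore $A$ itself has such a filtration. In other words,
there are bimodules $\Phi_0=0,\Phi_1,\dots,\Phi_l \cong A$ and fiber
sequences
\begin{equation}\label{Phi}
Q_i \otimes_k A \longrightarrow \Phi_{i-1} \longrightarrow \Phi_i,
\qquad 1 \leq i \leq l.
\end{equation}

We define by induction presentable stable categories $\M_i$ and
colimit-preserving functors $F_i:\D(A) \to \M_i$, $G_i:\M_i \to
\D(A)$ such that $G_i \circ F_i \cong - \otimes_A \Phi_i$. Put
$\M_0=0$. Let $\M_i$ be the category of triples $\langle V,Y,f
\rangle$, where $V \in \D(k)$, $Y \in \M_{i-1}$, and $f:V \otimes_k A
\to G_{i-1}(Y)$ is a map of $A$-modules. Put
$$
G_i\langle V,Y,f \rangle = \Cone(f), \qquad
F_i(Z) = \langle Z \otimes_A Q_i,F_{i-1}(Z),f_Z \rangle,
$$
where $f_Z$ is induced by the first map in \eqref{Phi}. Then $G_i
\circ F_i$ is as required.

Embed $\M_{i-1}$ into $\M_i$ by $Y \mapsto \langle 0,Y,0
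\rangle$. This embedding is fully faithful, it preserves compact
objects, and $G_i$ restricts to $G_{i-1}$. Let $b_i = \langle
k[-1],0,0 \rangle \in \M_i$. The spectrum of maps from $b_i$ to
$\langle V,Y,f \rangle$ is the cone of the map $V \to G_{i-1}(Y)$
adjoint to $f$. Hence $b_i$ is compact, and for $Y \in \M_{i-1}$ we
have
$$
G_i(b_i) \cong A, \quad \End(b_i) \cong k, \quad
\Hom(b_i,Y) \cong G_{i-1}(Y), \quad \Hom(Y,b_i)=0.
$$
Every triple is an extension of $\langle V,0,0 \rangle$ by $\langle
0,Y,0 \rangle$, so $b_1,\dots,b_l$ generate $\M_l$. Therefore $b =
\bigoplus_i b_i[im]$ is a compact generator, and $\M_l \cong \D(B)$
with $B = \End(b)$. Take $F=F_l$ and $G=G_l$. The formulas above give
(i)--(iii). If the sequences \eqref{Phi} are $k$-linear, so is the
whole construction.
\end{proof}

\subsection{The retraction.}

Assume given rings $A$, $B$ and colimit-preserving functors $F:\D(A)
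\to \D(B)$, $G:\D(B) \to \D(A)$, together with equivalences $G \circ
F \cong \id$ and $G(B) \cong \bigoplus_{i=1}^l A[im]$. Assume also
given a ring map $S \to A$ with fiber $I$. Consider the category
$$
\N = \D(B) \times_{\D(A)} \D(S),
$$
where the product is taken with respect to $G$ and $- \otimes_S
A$. Its objects are pairs $\langle Y,Z \rangle$ equipped with an
equivalence $G(Y) \cong Z \otimes_S A$, and colimits are computed
componentwise. It has two distinguished objects,
$$
\wt{b} = \Bigl\langle B,\bigoplus_{i=1}^l S[im] \Bigr\rangle, \qquad
\wt{x} = \langle F(A),S \rangle.
$$
Denote by $\rho:\N \to \D(B)$ the projection. For any $z = \langle
Y,Z \rangle$ and $z' = \langle Y',Z' \rangle$, we have a fiber
sequence
\begin{equation}\label{hom.N}
\Hom_S(Z,Z' \otimes_S I) \longrightarrow \Hom_\N(z,z')
\overset{\rho}{\longrightarrow} \Hom_B(Y,Y').
\end{equation}
In particular, $\wt{b}$ is compact. Put $\wt{B} = \End(\wt{b})$. Then
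$\rho$ induces a ring map $\wt{B} \to B$ whose fiber is
\begin{equation}\label{ideal}
\bigoplus_{1 \leq i,j \leq l}I[(j-i)m].
\end{equation}

\begin{prop}\label{retr}
Assume that $\wt{x}$ lies in the localizing subcategory of $\N$
generated by $\wt{b}$. Then for every localizing invariant $E$, the
spectrum $E(S,A)$ is a retract of $E(\wt{B},B)$.
\end{prop}

\begin{proof}
Let $\wt{\Pp} \subset \wt{\C} \subset \N$ be the thick subcategories
generated by $\wt{b}$, resp.\ by $\wt{b}$ and $\wt{x}$. Let $\Pp
\subset \C \subset \D(B)$ be the thick subcategories generated by
$B$, resp.\ by $B$ and $F(A)$. All four are essentially small, and we
have $\wt{\Pp} \cong \Perf(\wt{B})$ and $\Pp = \Perf(B)$. The second
component of any object of $\wt{\C}$ is a perfect $S$-module, and $G$
sends $\C$ into $\Perf(A)$. So there is a commutative diagram
$$
\begin{CD}
\Perf(S) @>>> \wt{\C} @>>> \Perf(S)\\
@VVV @VV{\rho}V @VVV\\
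\Perf(A) @>{F}>> \C @>{G}>> \Perf(A).
\end{CD}
$$
The first functor in the top row sends $Z$ to $\langle F(Z \otimes_S
A),Z \rangle$, and the second one is the projection. The two rows
compose to the identity, compatibly. Therefore $E(S,A)$ is a retract
of the fiber of the map $E(\wt{\C}) \to E(\C)$.

To identify this fiber with $E(\wt{B},B)$, it suffices to show that
$$
\rho:\wt{\C}/\wt{\Pp} \to \C/\Pp
$$
is an equivalence up to idempotent completion. Its image contains the
generator $F(A)$, so we only need to prove that it is fully faithful.

Take $z,y \in \wt{\C}$. By assumption, $y$ lies in the localizing
subcategory generated by the compact object $\wt{b}$. Hence $y \cong
\colim c_\alpha$ for a filtered system of objects $c_\alpha \in
\wt{\Pp}$. Then $\rho(y) \cong \colim\rho(c_\alpha)$ with
$\rho(c_\alpha) \in \Pp$. Since the objects of $\wt{\Pp}$ and $\Pp$
are compact in $\N$ and $\D(B)$, formula \eqref{quot} applies to both
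systems. Thus the map induced by $\rho$ on maps from $z$ to $y$ in
the quotient is the map between the cones of the rows of the square
$$
\begin{CD}
\colim\Hom_\N(z,c_\alpha) @>>> \Hom_\N(z,y)\\
@VVV @VVV\\
\colim\Hom_B(\rho(z),\rho(c_\alpha)) @>>> \Hom_B(\rho(z),\rho(y)).
\end{CD}
$$
Since the second component $Z$ of $z$ is perfect, the first term of
\eqref{hom.N} commutes with colimits in $z'$. So the fibers of the
two columns agree, and the square is cartesian.
\end{proof}

\subsection{Negative extensions.}

We now prove Theorem~\ref{nil}. Fix $k$, $A$ and $a$ as in the
theorem, and take $l$ from Lemma~\ref{model}. A ring $S$ is {\em
augmented} if it is equipped with ring maps $A \to S \to A$ whose
composition is the identity. The fiber $I$ of $S \to A$ is then
equivalent to $S/A$ as an $A$-bimodule.

\begin{lemma}\label{base}
If $S$ is augmented and $S/A$ is $n$-negative for some $n \geq
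l(a+1)$, then $\K(S,A)=0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{model} with $m=a+1$. The functor
$$
\sigma:\D(B) \to \N, \qquad \sigma(Y) = \langle Y,G(Y) \otimes_A S
\rangle
$$
preserves colimits, and it sends $B$ to $\wt{b}$ and $F(A)$ to
$\wt{x}$. Since $B$ generates $\D(B)$, Proposition~\ref{retr}
applies. It remains to show that $\K(\wt{B},B)=0$.

The functor $\sigma$ gives a section $B \to \wt{B}$ of the map
$\wt{B} \to B$, hence a ring map $k^l \to \wt{B}$. As a right
$k^l$-module, $\wt{B}/k^l$ is the sum of $B/k^l$ and the module
\eqref{ideal}. By Lemma~\ref{model}~(iii), the first summand has
Tor-amplitude $\leq a-m=-1$. For any left $k$-module $Y$, we have $I
\otimes_k Y \cong I \otimes_A (A \otimes_k Y)$, so $I$ has
Tor-amplitude $\leq a-n$ over $k$. Hence \eqref{ideal} has
Tor-amplitude at most
$$
a-n+(l-1)m = l(a+1)-n-1 \leq -1.
$$
Thus both $B$ and $\wt{B}$ satisfy the assumptions of
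Theorem~\ref{BuL}, with $\pi_0=k^l$, and $\K(\wt{B}) \cong \K(k^l)
\cong \K(B)$.
\end{proof}

To lower the bound on $n$, we build a given ring out of cells.

\begin{lemma}\label{cell.le}
Let $n \geq 1$. Assume given ring maps $A \to S' \to S$ such that
$S/A$ is $n$-negative, and the fiber $W$ of $S' \to S$ is
$(n+1)$-negative. Then $S'/A$ is $n$-negative, the fiber $W'$ of the
canonical map $S'\langle W \rangle \to S$ is $(n+1)$-negative, and
the map $W \to W'$ is nullhomotopic.
\end{lemma}

\begin{proof}
The fiber sequence $W \to S'/A \to S/A$ shows that $S'/A$ is
$n$-negative, so that $S'$ is $0$-negative. The map $S' \to S'\langle
W \rangle$ factors, over $S$, through the bimodule $\Cone(W \to S')
\cong S$. This shows that $W \to W'$ is nullhomotopic. It also gives
a bimodule section $S \to S'\langle W \rangle$ whose cone is $W'$.

By \eqref{cells}, this cone has an exhaustive filtration. Its graded
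pieces are the cone of the unit map $W[1] \to S' \otimes_A W[1]
\otimes_A S'$, and the bimodules $S' \otimes_A (W[1] \otimes_A
S')^{\otimes_A j}$ with $j \geq 2$. The first piece is an extension
of $S' \otimes_A W[1] \otimes_A (S'/A)$ by $(S'/A) \otimes_A
W[1]$. Each of the tensor products listed has at least two
$n$-negative factors, and the other factors are $0$-negative. So $W'$
is $2n$-negative, and $2n \geq n+1$.
\end{proof}

\begin{lemma}\label{step}
Let $n \geq 1$. Assume that $\K(C,A)=0$ for every augmented ring $C$
such that $C/A$ is $(n+1)$-negative. Then $\K(A) \cong \K(S)$ for
every ring map $A \to S$ such that $S/A$ is $n$-negative.
\end{lemma}

\begin{proof}
Put $S_0=A$. Given $S_i \to S$, let $W_i$ be its fiber, and put
$S_{i+1} = S_i\langle W_i \rangle$. The bimodule $W_0 = (S/A)[-1]$ is
$(n+1)$-negative. By Lemma~\ref{cell.le} and induction, every $W_i$
is $(n+1)$-negative, every $S_i$ is $0$-negative, and $\colim
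W_i=0$. Hence $S \cong \colim S_i$, and it suffices to prove that
$\K(S_i) \cong \K(S_{i+1})$ for every $i$.

Apply Theorem~\ref{LT} to the diagram $A \leftarrow T_A(W_i) \to
S_i$. We get a ring $C$ and a fiber sequence
$$
\K(C,A) \longrightarrow \K(S_i) \longrightarrow \K(S_{i+1}).
$$
The maps $A \to T_A(W_i) \to C \to A$ make $C$ an augmented ring. By
the first sequence in \eqref{C.fib}, the fiber of its augmentation is
$$
(W_i \otimes_A T_A(W_i)) \otimes_{T_A(W_i)} S_i \cong W_i \otimes_A
S_i.
$$
This bimodule is $(n+1)$-negative, so $\K(C,A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nil}]
By Lemma~\ref{base}, the assumption of Lemma~\ref{step} holds for
large $n$. The conclusion of Lemma~\ref{step} for $n$ implies its
assumption for $n-1$. By descending induction, the conclusion holds
for $n=1$.
\end{proof}

\subsection{Nilpotent extensions.}

Next we prove Theorem~\ref{trunc}. Fix $k$, $A$ and $E$ as in that
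theorem. Choose $a \geq 0$ such that $A$ is $(-a)$-connective, and
take $l$ from Lemma~\ref{model}. Write $E_A(R) = E(A \otimes_k R)$.

\begin{lemma}\label{base.2}
Let $R \to R'$ be a map of connective DG $k$-algebras whose fiber $J$
is $n$-connective for some $n > la$. Then $E_A(R) \cong E_A(R')$.
\end{lemma}

\begin{proof}
Apply the $k$-linear version of Lemma~\ref{model} with $m=-a$. By
Lemma~\ref{model}~(iii), the algebra $B$ is connective. The functors
$F$, $G$ are given by $k$-linear bimodules. Tensoring these bimodules
with $R$ and $R'$, we get functors $F_R$, $G_R$ between $\D(A
\otimes_k R)$ and $\D(B \otimes_k R)$, and similarly $F_{R'}$,
$G_{R'}$. They commute with $- \otimes_R R'$.

Form the category $\N$ for the functors $F_{R'}$, $G_{R'}$ and the
ring map $A \otimes_k R \to A \otimes_k R'$. The functor
$$
\D(B \otimes_k R) \to \N, \qquad Y \mapsto \langle Y \otimes_R
R',G_R(Y) \rangle
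$$
preserves colimits, sends the free module to $\wt{b}$, and sends
$F_R(A \otimes_k R)$ to $\wt{x}$. So Proposition~\ref{retr} applies,
and it suffices to show that $E$ inverts the resulting map of DG
$k$-algebras $\wt{B} \to B \otimes_k R'$. The target of this map is
connective. Its fiber is \eqref{ideal} with $I = A \otimes_k J$, and
this is $1$-connective, since $n-a-(l-1)a \geq 1$. Thus $\wt{B}$ is
connective, and the map is an isomorphism on $\pi_0$. Since $E$ is
truncating, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trunc}]
Let $R \to R'$ be a map of connective DG $k$-algebras with
$n$-connective fiber $J$, where $n \geq 0$. Then $R'$ is obtained
from $R$ by adjoining cells of degrees $\geq n+1$. Hence $R'' = R'
*_R R'$ is obtained from $R'$ in the same way, and the folding map
$R'' \to R'$ has an $(n+1)$-connective fiber. Let $C$ be the algebra
that Theorem~\ref{LT} associates to the diagram $R' \leftarrow R \to
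R'$. By \eqref{C.fib}, the fiber of $R \to C$ is $J \otimes_R J$. It
is $2n$-connective, and in particular, $C$ is connective. By
Theorem~\ref{LT}, if $E_A$ inverts $R'' \to R'$, then it inverts $C
\to R'$. Therefore $E_A$ inverts $R \to R'$ as soon as it inverts
both maps
\begin{equation}\label{two}
R'' \to R', \qquad R \to C.
\end{equation}

If $n \geq 1$, both maps \eqref{two} have $(n+1)$-connective
fibers. By Lemma~\ref{base.2} and descending induction on $n$, $E_A$
inverts all maps with $1$-connective fiber. In particular, $E_A(R)
\cong E_A(\pi_0R)$ for every connective $R$, and $E_A$ inverts every
map of connective algebras that is an isomorphism on $\pi_0$.

It remains to consider a surjection $R \to R'$ of ordinary algebras
with nilpotent kernel $J$. Filtering by the powers of $J$, we may
assume that $J^2=0$. Then $J \otimes_R J \to R$ vanishes on $\pi_0$,
so both maps \eqref{two} are isomorphisms on $\pi_0$.
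\end{proof}

\subsection{Proofs of the corollaries.}

All that is left is to specialize the two theorems.

\begin{proof}[Proof of Corollary~\ref{nil.corr}]
We have $T_A(M) \cong A *_{T_A(M[-1])} A$, where both maps are the
augmentation. For this pushout, the ring $C$ of Theorem~\ref{LT} is
augmented, and $C/A \cong M[-1]$ by \eqref{C.fib}. This bimodule is
$1$-negative. So $\K(C,A)=0$ by Theorem~\ref{nil}, and this proves
(i).

The ring $A[t_1,\dots,t_r]$ satisfies the assumptions of
Theorem~\ref{nil} over the regular ring $k[t_1,\dots,t_r]$. So (ii)
follows by induction on $r$ from (i), applied to the diagonal
bimodule.

For (iii), let $C$ be the ring associated to $A_1 \leftarrow A \to
A_2$. The second sequence in \eqref{C.fib} gives $C/A \cong (A_1/A)
\otimes_A (A_2/A)[-1]$, which is $1$-negative. Hence $\K(A) \cong
\K(C)$, and Theorem~\ref{LT} gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{trunc.corr}]
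Apply Theorem~\ref{trunc} to the invariants listed in
Subsection~\ref{loc.subs}. The first one gives the statement about
$TC$. Over $\QQ$, we find that relative $\K$ equals relative $HC^-$
and relative $HP$ vanishes; now use the fiber sequence $HC[1] \to
HC^- \to HP$. Over $\F_p$, we find that $\K(A_R,A_{R'})[1/p]=0$. The
relative spectrum is then a module over $\K(\F_p)_{(p)} \cong
H(\Z_{(p)})$, and so it is an Eilenberg-Maclane spectrum, as in
\cite{ka}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gr.corr}]
Part (i) follows from Example~\ref{gr.exa}, with $a=0$.

For (ii), write $G$ as the fundamental group of the quotient graph of
groups. Both $\K(k[-])$ and $\Wh^k(-)$ commute with filtered
colimits, so we may assume that the graph is finite. We may also
assume that it has an edge. Let $H$ be the set of its half-edges, and
define three groupoids with object set $H$. The groupoid $\G_0$ has
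no maps between distinct objects, and each half of an edge $e$ has
automorphism group $G_e$. The groupoid $\G_1$ has one connected
component for each vertex $v$; it consists of the half-edges at $v$
and has automorphism group $G_v$. The groupoid $\G_2$ has one
component for each edge $e$; it consists of the two halves of $e$ and
has automorphism group $G_e$. There are faithful functors $\G_1
\leftarrow \G_0 \to \G_2$ that are the identity on objects. By
Bass--Serre theory, the homotopy pushout of the classifying spaces is
$B\G$, where $\G$ is a connected groupoid with object set $H$ and
automorphism group $G$.

Put $A_i = k[\G_i]$. Since $\D(A_i)$ is the category of local systems
of $k$-modules on $B\G_i$, formula \eqref{push.mod} shows that $A_1
*_{A_0} A_2 \cong k[\G]$, a matrix ring over $k[G]$. The ring $A_0$
is the product of two copies of $k[G_e]$ for each edge $e$, so it
satisfies the assumptions of Theorem~\ref{nil} over $k^H$. For
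$i=1,2$, the morphisms of $\G_0$ act freely on those of $\G_i$, so
$A_i/A_0$ is a projective right
$A_0$-module. Corollary~\ref{nil.corr}~(iii) and Morita invariance
now give a fiber sequence
$$
\bigoplus_e\K(k[G_e])^{\oplus 2} \longrightarrow
\bigoplus_v\K(k[G_v]) \oplus \bigoplus_e\K(k[G_e]) \longrightarrow
\K(k[G]).
$$
Cancelling one copy of $\bigoplus_e\K(k[G_e])$, we obtain the
required sequence. The assembly map is natural for groupoids, and its
source sends homotopy pushouts of classifying spaces to pushouts of
spectra. Hence we get the same sequence for $\Wh^k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hier}]
By induction on $n$, every subgroup of a group with a hierarchy of
length $n$ has a hierarchy of length $n$. By induction again, using
the chain complex of the tree, such a group has cohomological
dimension $\leq n$. So if $G$ has a hierarchy of length $n+1$, then
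Corollary~\ref{gr.corr}~(ii) applies to its action on the tree. By
induction, $\Wh^k$ vanishes for all vertex and edge stabilizers, and
therefore also for $G$.
\end{proof}

\end{document}
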